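\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\half}{\tfrac12}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Simultaneous non-vanishing of quadratic twists for three L-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quadratic characters at which the twisted central values of three cusp forms on $\PGL_2$ are all non-zero. Over any number field, we show that if there is one such character then there are infinitely many. When the triple product L-function does not vanish at the center and a local sign condition holds, we get polynomially many. Both results come from Garrett's integral, carried over to the metaplectic group. Maass forms are included.
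\end{abstract}
\maketitle

\section{Introduction}

This paper is about the non-vanishing of several L-functions at the same quadratic twist. In rough terms the setting is as follows. Let $f$ be a holomorphic or Maass eigenform. There is a form of half-integral weight whose normalized Fourier coefficients $c(d)$ satisfy
$$|c(d)|^2\approx L(\half,f\otimes\chi_d).$$
Given three eigenforms, their common non-vanishing twists are therefore recorded by the series
\begin{equation}\label{eq:triple}
\sum_{n}\frac{c_1(n)c_2(n)c_3(n)}{|n|^{w}}.
\end{equation}
The first moment of the product of the three L-values is far out of reach. The series \eqref{eq:triple} sees only their square roots, and it turns out that a version of it has a functional equation, and sometimes a pole at $w=3/4$. We show that a series supported on too few square classes can have neither.

We first recall what is known about the problem.

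\section{Waldspurger's Non-vanishing Theorem}

Let $F$ be a number field with adele ring $\A$, and let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A)$. Waldspurger \cite{W2} showed that if some quadratic twist of $\pi$ has root number $+1$, then some quadratic twist has a non-zero central value. Friedberg and Hoffstein \cite{FH} gave another proof, producing infinitely many twists, by continuing the series
\begin{equation}\label{eq:dds}
\sum_d \frac{L(s,\pi\otimes\chi_d)}{|d|^{w}}
\end{equation}
past the point $(\half,1)$.

Bump, Friedberg and Hoffstein \cite{BFH2} extended the study of \eqref{eq:dds} to L-functions of degree three. From degree four on, its group of functional equations is infinite and the method stops. Hoffstein and Kontorovich \cite[\S1.4]{HoK} explain this, and raise the question of a common non-vanishing twist for two forms on $\GL_2$. Li \cite{Li} has since reached degree four, with the second moment of the quadratic twists of one holomorphic form. Over $\Q$, simultaneous non-vanishing for a finite family is deduced from Goldfeld's conjecture in \cite{Gol}. That conjecture is not available for Maass forms, nor for general forms over number fields.

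We go on to degree six, and consider
$$\mathcal L(\chi):=L(\half,\pi_1\otimes\chi)\,L(\half,\pi_2\otimes\chi)\,L(\half,\pi_3\otimes\chi).$$

\section{Non-vanishing for three L-functions}

Let $\pi_1,\pi_2,\pi_3$ be cuspidal automorphic representations of $\PGL_2(\A)$, not necessarily distinct. We count the trivial character as quadratic, and write $C(\chi)$ for the norm of the conductor of $\chi$. Define
$$\Xi:=\{\chi \text{ a quadratic character of }\A^\times/F^\times:\ \mathcal L(\chi)\neq0\}.$$
Our main result is

\begin{theorem}\label{thm:main}
If $\Xi$ is not empty, then it is infinite. In particular, if $L(\half,\pi_i)\ne0$ for $i=1,2,3$, then $\mathcal L(\chi)\neq0$ for infinitely many quadratic characters $\chi$.
\end{theorem}

There is no condition on the field, the ramification or the archimedean types. The pole of \eqref{eq:triple} gives a quantitative statement.

\begin{theorem}\label{thm:pole}
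Suppose that $\mathcal L(1)\neq0$, that $L(\half,\pi_1\times\pi_2\times\pi_3)\neq0$, and that at every place $v$
\begin{equation}\label{eq:signs}
\epsilon(\half,\pi_{1,v}\times\pi_{2,v}\times\pi_{3,v})=\prod_{i=1}^3\epsilon(\half,\pi_{i,v}).
\end{equation}
Then for every $\alpha<3/4$,
$$\sum_{\chi\in\Xi}\frac{|\mathcal L(\chi)|^{1/2}}{C(\chi)^{\alpha}}=\infty .$$
\end{theorem}

\begin{cor}\label{cor:count}
Keep these hypotheses, and suppose $L(\half,\pi_i\otimes\chi)\ll_\varepsilon C(\chi)^{\beta+\varepsilon}$ for each $i$. Then for every $\varepsilon>0$ there are arbitrarily large $X$ with
$$\#\{\chi\in\Xi: C(\chi)\le X\}\ \ge\ X^{\frac34-\frac{3\beta}2-\varepsilon}.$$
\end{cor}

The exponent is positive exactly when $\beta$ is subconvex, and such a $\beta$ is known over every number field \cite{MV}. Over $\Q$ we may take $\beta=3/8$ by \cite{BH}, which gives the exponent $3/16$. In level one we may take $\beta=1/3$ by \cite{CI} and \cite{PY}, and we get

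\begin{cor}\label{cor:maass}
Let $f_1,f_2,f_3$ be Hecke--Maass cusp forms for $\SL_2(\Z)$ with $L(\half,f_i)\neq0$. There are infinitely many fundamental discriminants $d$ with
$$L(\half,f_1\otimes\chi_d)L(\half,f_2\otimes\chi_d)L(\half,f_3\otimes\chi_d)\ne0 .$$
If also $\int_{\SL_2(\Z)\backslash\mathbb H} f_1f_2f_3\neq0$, then for arbitrarily large $X$ at least $X^{1/4-\varepsilon}$ of them have $|d|\le X$.
\end{cor}

A positive proportion of these forms have $L(\half,f)\ne0$, see \cite{BHS}.

\begin{remark}
The set $\Xi$ can be empty. For instance, the level one forms of weights $12$ and $18$ have opposite root numbers at every quadratic twist. One expects root numbers to be the only obstruction. We do not prove this: our theorems need one common twist to start from.
\end{remark}

The integral we use is that of Garrett \cite{Ga} and Piatetski-Shapiro and Rallis \cite{PSR}, with genuine forms in place of forms of integral weight. It is then no longer an Euler product. A related triple convolution appears in the work of Katsurada and Kim \cite{KK}. The residue is found with a see-saw, as in Harris and Kudla \cite{HK}. Theorem \ref{thm:main} is reduced to the principle that a Dirichlet series with a functional equation of degree zero is a Dirichlet polynomial, for which see Conrey and Ghosh \cite{CG}. We prove the variant that we need.

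\section{Preliminaries}

Fix a non-trivial character $\psi$ of $\A/F$. For $d\in F^\times$ put $\psi_d(x)=\psi(dx)$, and let $\chi_d$ be the character attached to $F(\sqrt d)$. At a finite place $v$ we write $\varpi=\varpi_v$ for a uniformizer and $q=q_v$ for the size of the residue field. We always write $\sigma=\Re(s)$. Put
$$n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad a(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}.$$
The double cover of $\Sp_{2n}$ is $\Mp_{2n}$. Rational and unipotent elements are lifted canonically. Other elements are lifted arbitrarily when the choice does not matter.

\subsection{Forms of half-integral weight}
We refer to \cite{W1} and \cite{W2}, and also to \cite{GS} for the sign in (W1). To a cuspidal $\pi$ on $\PGL_2(\A)$ is attached a finite packet $\mathrm{Wd}(\pi)$ of genuine cuspidal representations $\tau$ of $\Mp_2(\A)$. For $\phi\in\tau$ define
$$W_{\phi,d}(g):=\int_{F\backslash\A}\phi(n(b)g)\psi(-db)\,db .$$
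We call $\tau$ \emph{$d$-generic} if this is not identically zero on $\tau$. In that case $L(\half,\pi\otimes\chi_d)\ne0$.

\medskip
(W1) Suppose $L(\half,\pi)\neq0$. Let $B$ be a quaternion algebra to which $\pi$ has a Jacquet--Langlands transfer $\pi^B$, and let $V_B$ be its trace zero subspace with the form $x\mapsto x^2$. The theta lift of $\pi^B$ is a member of $\mathrm{Wd}(\pi)$, and is $1$-generic if $B$ is split. Its lift back to $O(V_B)=SO(V_B)\times\{\pm1\}$ is $\pi^B$, on which $-1\in O(V_B)(F_v)$ acts by $\epsilon(B_v)\epsilon(\half,\pi_v)$. Here $\epsilon(B_v)=\pm1$ is the Hasse invariant.

\medskip
(W2) Local $\psi_d$-Whittaker functionals on $\tau_v$ are unique up to scalars. The representation $\tau_v$ is tempered, or is a principal series with the same exponent as $\pi_v$. This exponent is at most $7/64$ by \cite{BB}. So for $k$ in a maximal compact subgroup, and any $N$, a Whittaker function of $\tau_v$ satisfies
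\begin{equation}\label{eq:wbound}
W(a(t)k)\ll |t|^{7/8}(1+|t|)^{-N}.
\end{equation}
Let $v$ be odd, with $\pi_v$ and $\psi_v$ unramified, and let $\operatorname{ord}_v d\in\{0,1\}$. The spherical $\psi_d$-Whittaker function $W^\circ_{v,d}$ can be normalized by $W^\circ_{v,d}(1)=1$. It vanishes at $a(t)$ for $|t|>1$, and for $k\geq0$
\begin{equation}\label{eq:sph}
|W^\circ_{v,d}(a(\varpi^k))|=q^{-k}\bigl|\lambda(\varpi^k)-\chi_d(\varpi)q^{-1/2}\lambda(\varpi^{k-1})\bigr|\le (2k+1)q^{-k+7k/64}.
\end{equation}
Here $\lambda$ denotes the normalized Hecke eigenvalues of $\pi$, $\lambda(\varpi^{-1})=0$, and $\chi_d(\varpi)=0$ if $\operatorname{ord}_vd=1$. See also \cite{BFH1}.

\medskip
(W3) Let $S$ be a large enough finite set of places, containing the archimedean ones. Every class in $F^\times/F^{\times2}$ then has a representative $d$ with $\operatorname{ord}_vd\in\{0,1\}$ for all $v\notin S$, and we always use such a representative. Note that $|d|_S:=\prod_{v\in S}|d|_v\asymp C(\chi_d)$.

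For $v\in S$ fix representatives $\delta$ of $F_v^\times/F_v^{\times2}$, and for each a $\psi_\delta$-Whittaker model $\phi_v\mapsto W_{\phi_v,\delta}$, taken to be zero if there is none. If $d=\delta r^2$, put $W_{\phi_v,d}(g):=W_{\phi_v,\delta}(a(r)g)$. For pure tensors $\phi$ with a fixed spherical component outside $S$ we have
\begin{equation}\label{eq:fact}
W_{\phi,d}(g)=c(d)\prod_{v\in S}W_{\phi_v,d}(g_v)\prod_{v\notin S}W^\circ_{v,d}(g_v),
\end{equation}
where we set $c(d)=0$ unless $\tau$ is $d$-generic. Waldspurger's formula (see \cite{BM}, \cite{CQ}, \cite{Qiu}) gives
\begin{equation}\label{eq:wald}
|c(d)|^2\ll |L(\half,\pi\otimes\chi_d)|\,|d|_S^{-1},
\end{equation}
with a constant independent of $d$.

\medskip
We also need an average bound for Hecke eigenvalues. Since $\lambda(\varpi)^3=\lambda(\varpi^3)+2\lambda(\varpi)$, the automorphy of the symmetric cube \cite{KS} and Rankin--Selberg theory give
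\begin{equation}\label{eq:sixth}
\sum_{v\notin S}|\lambda(\varpi_v)|^6q_v^{-1-\sigma}\ll\log(1/\sigma),\qquad 0<\sigma\le\half .
\end{equation}

\subsection{The Eisenstein series}
Let $\Sp_6$ act on the right of the symplectic space with basis $e_1,e_2,e_3,e_1^*,e_2^*,e_3^*$. Let $G=\SL_2^3$, the $i$-th factor acting on $\langle e_i,e_i^*\rangle$. Let $P$ be the stabilizer of $L_0=\langle e_1^*,e_2^*,e_3^*\rangle$, with Levi elements $m(A)=\diag(A,{}^tA^{-1})$.

For a unitary Hecke character $\omega$, let $I(s,\omega)$ be the space of genuine functions on $\Mp_6(\A)$ with
$$f(u\,m(A)g)=\chi_\psi(\det A)\,\omega(\det A)\,|\det A|^{s+2}f(g).$$
Here $u$ is in the unipotent radical of $P$, and $\chi_\psi$ is the unitary genuine character given by the Weil index. A section $f_s$ is \emph{standard} if its restriction to the maximal compact subgroup $K$ is $K$-finite and independent of $s$.

The series $E(g,f_s)=\sum_{\gamma\in P(F)\backslash\Sp_6(F)}f_s(\gamma g)$ converges for $\sigma>2$. It continues meromorphically and satisfies
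\begin{equation}\label{eq:fe}
E(g,f_s)=E(g,Mf_s),
\end{equation}
where $M=\otimes M_v:I(s,\omega)\to I(-s,\omega^{-1})$ is the intertwining operator \cite{MW}. At a finite place, $M_v$ and its inverse are rational in $q^{-s}$. By the Gindikin--Karpelevich formula \cite{Gao}, $\otimes_{v\notin S}M_v$ multiplies the normalized spherical vector by
\begin{equation}\label{eq:gk}
m^S(s,\omega)=\frac{L^S(2s,\omega^2)\,L^S(2s-2,\omega^2)}{L^S(2s+1,\omega^2)\,L^S(2s+3,\omega^2)} .
\end{equation}

We use the following case of the regularized Siegel--Weil formula of Kudla and Rallis \cite{KR}. For the metaplectic group it is due to Ikeda \cite{Ik} and Ichino \cite{Ic}; see also \cite{GQT}.

\begin{theorem}[Siegel--Weil formula]\label{thm:sw}
Let $V$ be a ternary quadratic space over $F$, let $\Phi$ be a $K$-finite Schwartz function on $V(\A)^3$, and let $\theta(g,h;\Phi)$ be the theta kernel on $\Mp_6(\A)\times O(V)(\A)$. There is a Hecke operator $T$ for $O(V)$ at one finite place, acting as the identity on constants, such that $\theta(g,h;T\Phi)$ is rapidly decreasing in $h$. Moreover, for a quadratic $\omega$ and a standard section $f_s$ of $I(s,\omega)$,
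$$\int_{O(V)(F)\backslash O(V)(\A)}\theta(g,h;T\Phi)\,dh=\operatorname{Res}_{s=1/2}E(g,f_s).$$
\end{theorem}

Now take $\tau_i\in\mathrm{Wd}(\pi_i)$ and $\phi_i\in\tau_i$, and write $\phi(g)=\phi_1(g_1)\phi_2(g_2)\phi_3(g_3)$. The object of our study is
\begin{equation}\tag{Z}
Z(f_s,\phi):=\int_{G(F)\backslash G(\A)}E(g,f_s)\overline{\phi(g)}\,dg .
\end{equation}
Both factors are genuine, so the integrand is a function on $G(\A)$. As $\phi$ is rapidly decreasing, $Z(f_s,\phi)$ is meromorphic in $s$.

\section{Expectation of poles of the triple convolution}

This section is only motivation, and is not used in the proofs. We will see that (Z) is a version of \eqref{eq:triple} with $w=(1+s)/2$. So the center of the functional equation is $w=1/2$, and the pole in Theorem \ref{thm:sw} is at $w=3/4$.

For Maass forms of level one and $n<0$, the coefficient $c_i(n)$ is proportional to $|n|^{-1/4}\sum_Q f_i(z_Q)$, a sum over the Heegner points of discriminant $n$. Multiply three such sums and add over $|n|\le X$. There are about $X^{3/2}$ terms with $Q_1=Q_2=Q_3$, and they contribute about $X^{3/4}\int f_1f_2f_3$. This is why we expect a pole at $3/4$ governed by the triple product.

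A single square class contains only about $X^{1/2}$ integers up to $X$. If finitely many classes contributed, \eqref{eq:triple} would converge absolutely right up to the center of its functional equation. We expect this to be impossible.

\section{Local lemmas}

In this section we fix a place $v$, and all groups are taken over $F_v$. Let $w_1$ and $n_1(b)$ be the Weyl element and the element $n(b)$ of the first factor of $G$. For $t=(t_1,t_2,t_3)$ let $a(t)=(a(t_1),a(t_2),a(t_3))$, and let $\Delta(r)=a(r,r,r)$. Put
$$\gamma:=w_1m(A_0),\qquad A_0=\begin{pmatrix}1&1&1\\0&1&0\\0&0&1\end{pmatrix}.$$
Then $L_0\gamma=\langle e_1+e_2+e_3,\ e_1^*-e_2^*,\ e_1^*-e_3^*\rangle$. Its stabilizer in $G$ is $R=\Delta(\GL_1)N_0$, where
$$N_0=\{(n(b_1),n(b_2),n(b_3)):\ b_1+b_2+b_3=0\}.$$
Its orbit has dimension $6$, and so is open in $P\backslash\Sp_6$.

\begin{definition}
Let $W_d(g)$ be the product of the three local $\psi_d$-Whittaker functions in \eqref{eq:fact}, evaluated at $g_1,g_2,g_3$. Let
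$$Z_{v,d}(f_s,\phi):=\int_{N_0\backslash G}f_s(\gamma g)\overline{W_d(g)}\,dg .$$
\end{definition}

In the coordinates $g=n_1(b)a(t)k$, the measure is $db\,|t_1t_2t_3|^{-2}d^\times t\,dk$. We have
\begin{equation}\label{eq:equi}
f_s(\gamma\Delta(r)g)=\mu(r)|r|^{s+2}f_s(\gamma g),
\end{equation}
with a unitary genuine character $\mu$ independent of $s$. Left translation by $\Delta(r)$ multiplies the measure by $|r|^{-4}$. Hence for $d=\delta r^2$,
\begin{equation}\label{eq:scale}
|Z_{v,d}(f_s,\phi)|=|r|^{2-\sigma}|Z_{v,\delta}(f_s,\phi)|,
\end{equation}
and the same holds with absolute values inside the integrals.

\begin{lemma}\label{lem:height}
In the Iwasawa decomposition $\gamma n_1(b)a(t)=u\,m(A)k$ we have
$$|\det A|\asymp H(b,t):=\frac{|t_1t_2t_3|}{\max(|t_1|^2,|t_2|^2,|t_3|^2,|b|)},$$
with equality if $v$ is finite.
\end{lemma}

\begin{proof}
The element $m(A_0)$ commutes with $n_1(b)$. The first row of $A_0\diag(t)$ is $t$, so
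$$A_0\diag(t)=\ell\begin{pmatrix}y&0\\0&A'\end{pmatrix}k',\qquad \ell=\begin{pmatrix}1&0\\ *&1_2\end{pmatrix},$$
with $k'$ in the maximal compact subgroup of $\GL_3$. Here $|y|\asymp\max|t_i|$ and $|\det A'|=|t_1t_2t_3/y|$.

The unipotent element $m(\ell)$ preserves $L_0w_1n_1(b)=\langle e_1+be_1^*,e_2^*,e_3^*\rangle$, so it does not affect $\det A$. The element $m(\diag(1,A'))$ commutes with $w_1n_1(b)$ and contributes $|\det A'|$. What is left is $w\,n(b)a(y)$ in the first $\SL_2$, which contributes $\asymp|y|/\max(|y|^2,|b|)$. At a finite place each $\asymp$ is an equality.
\end{proof}

\begin{lemma}\label{lem:conv}
For a standard section, $Z_{v,d}(f_s,\phi)$ converges absolutely and is holomorphic for $\sigma>-1/2$. If $v$ is finite, it depends only on $q^{-s}$.
\end{lemma}

\begin{proof}
We have
$$\int H(b,t)^{\sigma+2}db\ll|t_1t_2t_3|^{\sigma+2}(\max|t_i|)^{-2\sigma-2},$$
and $\max|t_i|\ge|t_1t_2t_3|^{1/3}$. By \eqref{eq:wbound}, the integral is then bounded by $\sup_K|f_s|$ times a multiple of
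$$\Bigl(\int_{F_v^\times}|t|^{\frac{\sigma+1}3-\frac18}(1+|t|)^{-N}d^\times t\Bigr)^3 .$$
This converges for $\sigma>-5/8$. The last statement is true of the integrand.
\end{proof}

\begin{lemma}\label{lem:unr}
Let $v\notin S$, let $\omega_v$ be unramified, and let $f_s$ be spherical with $f_s(1)=1$. Then
$$Z_{v,d}=1+\sum_{j\ge1}z_{v,d}(j)\,\omega(\varpi)^jq^{-js},$$
where the $z_{v,d}(j)$ do not depend on $s$ or $\omega$, and
\begin{equation}\label{eq:zj}
|z_{v,d}(j)|\le(2j+1)^6q^{-2j/3},\qquad z_{v,d}(1)\ll\frac1q\prod_{i=1}^3\bigl(1+|\lambda_i(\varpi)|\bigr).
\end{equation}
The same bounds hold with absolute values inside the integral.
\end{lemma}

\begin{proof}
The integrand is right invariant under $G(\mathcal O_v)$. It vanishes unless $|t_i|=q^{-k_i}$ with all $k_i\ge0$. Let $k=\min k_i$, and define $l\ge0$ by $\max(q^{-2k},|b|)=q^{l-2k}$. Then $H(b,t)=q^{-j}$ with
$$j=k_1+k_2+k_3-2k+l .$$
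In particular $k_i\le j$ for each $i$. By Lemma \ref{lem:height}, $f_s(\gamma n_1(b)a(t))$ is $\omega(\varpi)^jq^{-j(s+2)}$ times a number of modulus one which is independent of $s$ and $\omega$.

If $j=0$, then $n_1(b)a(t)\in G(\mathcal O_v)$, and this region contributes $1$. In general the set of $b$ with given $l$ has measure at most $q^{l-2k}$. Write the absolute value in \eqref{eq:sph}, for $\pi_i$ at $a(\varpi^{k_i})$, as $q^{-k_i}y_i(k_i)$. The region with given $k_1,k_2,k_3,l$ then contributes to $z_{v,d}(j)$ at most
$$q^{-2j}q^{l-2k}\prod_i q^{k_i}y_i(k_i)=q^{-j}\prod_iy_i(k_i).$$
There are at most $(j+1)^3$ regions for each $j$. Now use $y_i(k_i)\le(2j+1)q^{7j/64}$ and $21/64<1/3$. For $j=1$ use $y_i(k_i)\le1+|\lambda_i(\varpi)|$.
\end{proof}

The lifts of $\Delta(-1)$ are central in $\Mp_6$. So replacing $g$ by $\Delta(-1)g$ multiplies the integrand of $Z_{v,d}$ by $\eta_v\omega_v(-1)$, where the sign $\eta_v$ depends only on $\psi_v$ and the central characters of the $\tau_{i,v}$.

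\begin{definition}
A unitary Hecke character $\omega$ is \emph{admissible} if $\omega_v(-1)=\eta_v$ for all $v$.
\end{definition}

Admissible characters exist. Indeed $\eta_v=1$ for almost all $v$, and $\prod_v\eta_v=1$ because $\Delta(-1)$ is rational. So $(\eta_v)$ defines a character of the compact subgroup $(\prod_v\{\pm1\})/\{\pm1\}$ of $\A^\times/F^\times$, and any unitary extension will do. If $\omega$ is admissible, so is $\omega^{-1}$.

\begin{lemma}\label{lem:isolate}
Let $\omega$ be admissible and $v\in S$. Suppose that all three $\tau_{i,v}$ have a $\psi_d$-Whittaker model. Then there are vectors $\phi_{i,v}$ and a standard section $f_s$ with $Z_{v,d}(f_s,\phi)\not\equiv0$. If $v$ is finite, we can also arrange that $Z_{v,d'}(f_s,\phi)\equiv0$ whenever $d'/d\notin F_v^{\times2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:equi},
$$Z_{v,d'}=\int_{R\backslash G}f_s(\gamma g)J_{d'}(g)\,dg,\qquad J_{d'}(g)=\int_{F_v^\times}\mu(r)|r|^{s-2}\overline{W_{d'}(\Delta(r)g)}\,d^\times r .$$
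Start with vectors for which $W_d(1)\neq0$. Replace $\phi_{1,v}$ by $\int h(b)\,n(b)\phi_{1,v}\,db$, with $h$ a Schwartz function. For every $d'$, this multiplies $W_{d'}(\Delta(r))$ by $\widehat h(d'r^2)$, where $\widehat h(x)=\int h(b)\psi(bx)db$.

Take $\widehat h\ge0$ supported in a small neighborhood of $d$, with $\widehat h(d)>0$. Then $J_{d'}(1)=0$ if $d'/d$ is not a square. The integral $J_d(1)$ is over small neighborhoods of $r=1$ and $r=-1$. These contribute equally since $\omega$ is admissible. So $J_d(1)\neq0$ at $s=0$.

Let $v$ be finite. Choose a compact open subgroup $K_0\subset G(\mathcal O_v)$ over which the cover splits, so small that it fixes the vectors and that the inducing character is trivial on $P\cap\gamma K_0\gamma^{-1}$. The set $P\gamma K_0$ is open. Let $f_s$ be supported on it and equal to $1$ on $\gamma K_0$. This is a standard section, and $Z_{v,d'}$ is a positive multiple of $J_{d'}(1)$.

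Let $v$ be archimedean. As $J_d$ is continuous, a suitable smooth $f_0$ supported near $P\gamma$ gives $Z_{v,d}\ne0$ at $s=0$. By the bound in Lemma \ref{lem:conv}, so does a close enough $K$-finite approximation to $f_0$.
\end{proof}

\section{Rewriting the Global Integral}

Let $f_s$ be a factorizable standard section and $\phi$ a pure tensor. Take $S$ so large that all the data are unramified outside $S$. By \eqref{eq:zj} we may also assume $|Z_{v,d}-1|\le1/2$ for $v\notin S$ and $\sigma\ge0$.

\begin{definition}
Let $E_d(s,\omega):=\prod_{v\notin S}Z_{v,d}$, and $a_{v,d}:=q_v\,z_{v,d}(1)$.
\end{definition}

For $\sigma>0$, Lemma \ref{lem:unr} gives
\begin{equation}\label{eq:log}
\log E_d(s,\omega)=\sum_{v\notin S}\frac{a_{v,d}\,\omega(\varpi_v)}{q_v^{1+s}}+O(1),
\end{equation}
since the remaining terms at $v$ are $O(q_v^{-4/3})$. By \eqref{eq:zj}, \eqref{eq:sixth} and H\"older's inequality,
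\begin{equation}\label{eq:mean}
\sum_{v\notin S}\frac{1+|a_{v,d}|^2}{q_v^{1+\sigma}}\ll\log(1/\sigma),\qquad0<\sigma\le\half .
\end{equation}
Thus $E_d(s,\omega)$ converges absolutely and is non-zero for $\sigma>0$, with bounds uniform in $d$.

\begin{prop}\label{prop:unfold}
For $\sigma$ large,
\begin{equation}\label{eq:unfold}
Z(f_s,\phi)=\sum_{d\in F^\times/F^{\times2}}\kappa(d)\,E_d(s,\omega)\prod_{v\in S}Z_{v,d}(f_s,\phi),
\end{equation}
where $\kappa(d)$ is a fixed positive multiple of $\overline{c_1(d)c_2(d)c_3(d)}$. The $d$-th term is holomorphic for $\sigma>0$. Locally uniformly in that half-plane, it is
\begin{equation}\label{eq:term}
\ll|\mathcal L(\chi_d)|^{1/2}\,C(\chi_d)^{-(1+\sigma)/2}.
\end{equation}
\end{prop}

\begin{proof}
We start with the bound. By \eqref{eq:wald}, $\kappa(d)\ll|\mathcal L(\chi_d)|^{1/2}|d|_S^{-3/2}$. There are finitely many local square classes, so \eqref{eq:scale} and Lemma \ref{lem:conv} show that the product over $S$ is $\ll|d|_S^{1-\sigma/2}$. This gives \eqref{eq:term}, even with absolute values inside all the integrals. The central values grow at most polynomially in $C(\chi_d)$. So for large $\sigma$ the rearrangements below are absolutely convergent.

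We unfold as in \cite{Ga} and \cite{PSR}. The set $P(F)\backslash\Sp_6(F)$ is the set of Lagrangians $L$. Suppose $L$ meets $\langle e_i,e_i^*\rangle$ in a line. The unipotent subgroup of the $i$-th factor which fixes that line fixes $L$ pointwise, and is normal in the stabilizer of $L$. So the orbit of $L$ contributes zero, since $\phi_i$ is cuspidal.

The other Lagrangians form the orbit of $L_0\gamma$. This is shown in \cite{PSR} for the group of triples in $\GL_2$ with equal determinants. It holds for $G$ as well, because the diagonally embedded $\diag(x,1)$ stabilizes $L_0\gamma$. Hence
$$Z(f_s,\phi)=\int_{R(F)\backslash G(\A)}f_s(\gamma g)\overline{\phi(g)}\,dg .$$
The function $f_s(\gamma g)$ is left invariant under $N_0(\A)$, and
$$\int_{N_0(F)\backslash N_0(\A)}\phi(ug)\,du=\sum_{n\in F^\times}\prod_{i=1}^3W_{\phi_i,n}(g_i).$$
For $r\in F^\times$, translation by $\Delta(r)$ takes the $n$-th term to the $nr^2$-th. Therefore
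$$Z(f_s,\phi)=\frac12\sum_{d\in F^\times/F^{\times2}}\int_{N_0(\A)\backslash G(\A)}f_s(\gamma g)\prod_{i=1}^3\overline{W_{\phi_i,d}(g_i)}\,dg ,$$
and \eqref{eq:fact} gives \eqref{eq:unfold}.
\end{proof}

\section{Calculation for the residue at $s=1/2$}

We prove Theorem \ref{thm:pole} and Corollary \ref{cor:count} in this section.

\begin{prop}\label{prop:res}
Under the hypotheses of Theorem \ref{thm:pole}, there are $\tau_i\in\mathrm{Wd}(\pi_i)$, a pure tensor $\phi$ and a factorizable standard section $f_s$ such that $Z(f_s,\phi)$ has a pole at $s=1/2$.
\end{prop}

\begin{proof}
Since $L(\half,\pi_1\times\pi_2\times\pi_3)\neq0$, the theorem of Harris and Kudla \cite{HK} gives a quaternion algebra $B$ such that the trilinear period is non-zero on $\pi_1^B\otimes\pi_2^B\otimes\pi_3^B$. By \cite{Pr} and \cite{Lo}, $\epsilon(B_v)$ is the left side of \eqref{eq:signs}.

Let $V=V_B$, and let $\tau_i$ be the theta lift of $\pi_i^B$. By (W1), $\pi_i^B$ is spanned by the functions
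$$F_i(h)=\int_{\SL_2(F)\backslash\SL_2(\A)}\theta(g,h;\Phi_i)\overline{\phi_i(g)}\,dg,\qquad\phi_i\in\tau_i .$$
On the product $F_1F_2F_3$, the element $-1\in O(V)(F_v)$ acts by $\epsilon(B_v)^3\prod_i\epsilon(\half,\pi_{i,v})$. This is $1$ by \eqref{eq:signs}. We can therefore choose $K$-finite pure tensors $\Phi_i,\phi_i$ with
$$\int_{O(V)(F)\backslash O(V)(\A)}F_1F_2F_3\,dh\neq0 .$$

Apply Theorem \ref{thm:sw} to $\Phi=\Phi_1\otimes\Phi_2\otimes\Phi_3$. On $G$ we have $\theta(g,h;\Phi)=\prod_i\theta(g_i,h;\Phi_i)$. By rapid decay we may interchange the integrals over $g$ and $h$, and we get
$$\operatorname{Res}_{s=1/2}Z(f_s,\phi)=\int T(F_1F_2F_3)\,dh=\int F_1F_2F_3\,dh\neq0 .$$
Finally $f_s$ is a finite sum of factorizable standard sections, and one of them gives a pole.
\end{proof}

Suppose the sum in Theorem \ref{thm:pole} converges for some $\alpha<3/4$. We may assume $\alpha>1/2$. By \eqref{eq:term}, the series \eqref{eq:unfold} converges locally uniformly for $\sigma>2\alpha-1$. So $Z(f_s,\phi)$ is holomorphic there. But $2\alpha-1<1/2$, which contradicts Proposition \ref{prop:res}. This proves Theorem \ref{thm:pole}.

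If the count in Corollary \ref{cor:count} were below the stated bound for all large $X$, a dyadic decomposition would show that the sum converges at $\alpha=3/4-\varepsilon/2$. This proves Corollary \ref{cor:count}.

\section{Reduction to a single square class}

We turn to Theorem \ref{thm:main}. For the rest of the paper, suppose that $\Xi$ is finite and not empty. After twisting the $\pi_i$ by a member of $\Xi$, we may assume $\mathcal L(1)\neq0$. By (W1) we can choose each $\tau_i$ to be $1$-generic. Then
$$\mathcal D:=\{d\in F^\times/F^{\times2}:\ \tau_1,\tau_2,\tau_3\text{ are all $d$-generic}\}$$
is finite and contains $1$, and $\kappa(d)\ne0$ exactly for $d\in\mathcal D$.

Say that a set of places \emph{separates} $\mathcal D$ if any two elements of $\mathcal D$ lie in different square classes at one of its places. A non-square in $F$ is a non-square at infinitely many places. So there are two disjoint finite sets $S_1,S_2$ of finite places, each of which separates $\mathcal D$.

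Fix an admissible $\omega_0$. Take $S$ large, containing $S_1$, $S_2$, the places above $3$ and the places where $\omega_0$ ramifies. We also require that $S$ consist of all places above a finite set of places of $\Q$.

Let $\mathcal N$ be the infinite group of primitive Dirichlet characters whose order and conductor are powers of $3$. For $\nu\in\mathcal N$ put
$$\omega_\nu:=\omega_0\cdot(\nu\circ N_{F/\Q}),$$
so that $\omega_\nu(\varpi_v)=\omega_0(\varpi_v)\nu(q_v)$ for $v\notin S$. Since $\nu$ has odd order, $\omega_\nu$ is admissible and has the same archimedean components as $\omega_0$. It is unramified outside $S$.

\begin{lemma}\label{lem:cont}
Let $d\in\mathcal D$ and $\omega=\omega_\nu^{\pm1}$. Then $E_d(s,\omega)$ continues meromorphically to $\sigma>-1/2$. It has only finitely many zeros and poles on the line $\sigma=0$.
\end{lemma}

\begin{proof}
At every $v\in S$ use the data of Lemma \ref{lem:isolate} for $d$. Only the $d$-th term of \eqref{eq:unfold} survives. Its local factors at $S$ are holomorphic for $\sigma>-1/2$ and not identically zero, and the left side is meromorphic. This gives the continuation.

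Suppose there are zeros or poles at distinct points $it_1,\dots,it_J$. For small $\sigma>0$ use the inner product
$$\langle x,y\rangle_\sigma=\frac1{\log(1/\sigma)}\sum_{v\notin S}\frac{x_v\overline{y_v}}{q_v^{1+\sigma}} .$$
Let $x=(a_{v,d}\,\omega(\varpi_v))_v$ and $y^{(j)}=(q_v^{it_j})_v$. By \eqref{eq:log}, $|\langle x,y^{(j)}\rangle_\sigma|\ge1+o(1)$ as $\sigma\to0$. The function $\zeta_F(1+it)$ is finite and non-zero for $t\ne0$, so the $y^{(j)}$ are orthonormal in the limit. By Bessel's inequality $J\le\limsup\langle x,x\rangle_\sigma$, and this is finite by \eqref{eq:mean}.
\end{proof}

\begin{definition}
Let $A_d(s,\omega):=E_d(s,\omega)\,L^S(1+2s,\omega^2)\,L^S(3+2s,\omega^2)$.
\end{definition}

Lemma \ref{lem:cont} holds for $A_d$ too, since Hecke L-functions have no zeros and at most one pole on the line $\Re=1$. By \eqref{eq:log} and \eqref{eq:mean},
\begin{equation}\label{eq:growth}
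|\log A_d(s,\omega)|\ll\log(1/\sigma),\qquad0<\sigma\le\half,
\end{equation}
uniformly in $\Im(s)$.

\begin{prop}\label{prop:single}
For each $\nu\in\mathcal N$ there is a $d=d(\nu)\in\mathcal D$ such that for $|\sigma|<1/2$,
\begin{equation}\label{eq:single}
A_1(s,\omega_\nu)=\Gamma_d(s)\prod_{\substack{v\in S\\ v\nmid\infty}}\rho_{v,\nu}(q_v^{-s})\cdot A_d(-s,\omega_\nu^{-1}).
\end{equation}
Here $\Gamma_d$ is meromorphic in the strip and depends only on $d$. Each $\rho_{v,\nu}$ is meromorphic in the annulus $q_v^{-1/2}<|x|<q_v^{1/2}$. None of these functions is identically zero.
\end{prop}

\begin{proof}
Write $\omega=\omega_\nu$. The sum \eqref{eq:unfold} is finite, so by Lemma \ref{lem:cont} it is an identity of meromorphic functions for $\sigma>-1/2$. By linearity it also holds for combinations of standard sections with meromorphic coefficients. So \eqref{eq:fe} gives, for $|\sigma|<1/2$,
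\begin{multline}\label{eq:both}
\sum_{d\in\mathcal D}\kappa(d)E_d(s,\omega)\prod_{v\in S}Z_{v,d}(f_s,\phi)\\
=m^S(s,\omega)\sum_{d\in\mathcal D}\kappa(d)E_d(-s,\omega^{-1})\prod_{v\in S}Z_{v,d}(M_vf_s,\phi).
\end{multline}

First take, at every $v\in S$, the data of Lemma \ref{lem:isolate} for the class $1$. At the archimedean places we use the same data for all $\nu$. The left side of \eqref{eq:both} is then a single non-zero term. Hence some term on the right is not identically zero. Let $d$ be its index.

Now change the data at the places $v\in S_2$ only. Apply Lemma \ref{lem:isolate} to $\omega^{-1}$ and $d$. This gives vectors $\phi_{i,v}$ and a section $f'_{-s}$ of $I_v(-s,\omega^{-1})$. Use these vectors and the section $M_v^{-1}f'_{-s}$.

Since $S_2$ separates $\mathcal D$, only the term $d$ remains on the right, and it is still not identically zero. Since $S_1$ separates $\mathcal D$ and the data there are unchanged, only the term $1$ remains on the left. So that term is not identically zero either, and
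$$E_1(s,\omega)=\frac{\kappa(d)}{\kappa(1)}\,m^S(s,\omega)E_d(-s,\omega^{-1})\prod_{v\in S}\frac{Z_{v,d}(M_vf_s,\phi)}{Z_{v,1}(f_s,\phi)} .$$

Apply Hecke's functional equation to the numerator of \eqref{eq:gk}. It becomes $L^S(1-2s,\omega^{-2})L^S(3-2s,\omega^{-2})$ times local gamma factors at $S$. All the archimedean factors now depend on $\nu$ only through $d$. By Lemma \ref{lem:conv}, the factor at a finite $v\in S$ is meromorphic in $q_v^{-s}$. This is \eqref{eq:single}.
\end{proof}

\section{Analysis on the line $\Re(s)=0$}

We know nothing about $\Gamma_d$, so we cancel it. Since $\mathcal D$ is finite, infinitely many $\nu\in\mathcal N$ have the same $d=d(\nu)$.

\begin{prop}\label{prop:equal}
If $d(\nu)=d(\nu')$, then $A_1(s,\omega_\nu)=A_1(s,\omega_{\nu'})$.
\end{prop}

\begin{proof}
Put
$$D_1(s)=\frac{A_1(s,\omega_\nu)}{A_1(s,\omega_{\nu'})},\qquad D_2(s)=\frac{A_d(s,\omega_\nu^{-1})}{A_d(s,\omega_{\nu'}^{-1})}.$$
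The Dirichlet series for $\log D_j$ converges absolutely for $\sigma>0$. Hence so does $D_j(s)=\sum_m\alpha_j(m)m^{-s}$, where $m$ runs over the positive integers prime to $S$.

Divide \eqref{eq:single} for $\nu$ by the same equation for $\nu'$, and clear the finitely many poles in each closed annulus $q_v^{-1/4}\le|x|\le q_v^{1/4}$. We get
\begin{equation}\label{eq:Y}
Y(s):=R_1(s)D_1(s)=R_2(s)D_2(-s),\qquad|\sigma|\le\tfrac14 .
\end{equation}
Each $R_j$ is a non-zero product of Laurent series in the $q_v^{-s}$. Thus $R_j(s)=\sum_ur_j(u)u^{-s}$, where $u$ runs over the positive rationals composed of primes below $S$. This sum converges absolutely for $|\sigma|\le1/4$.

The function $Y$ is holomorphic off the line $\sigma=0$. By \eqref{eq:growth} it is $O(|\sigma|^{-C})$ there, for some $C$. By Lemma \ref{lem:cont} it has finitely many poles on the line. Choose a non-zero polynomial $Q$ such that $QY$ is holomorphic.

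The function $\log|QY|$ is subharmonic, and $\log(1/|\sigma|)$ is locally integrable. Averaging over discs of radius $1/8$ gives
\begin{equation}\label{eq:poly}
Q(s)Y(s)\ll(1+|s|)^{\deg Q},\qquad|\sigma|\le\tfrac18 .
\end{equation}

Define two locally finite, purely atomic measures on $\R$ by
$$\mu_+=\sum_{m,u}\alpha_1(m)r_1(u)\,\delta_{\log(um)},\qquad\mu_-=\sum_{m,u}\alpha_2(m)r_2(u)\,\delta_{\log(u/m)} .$$
For $h\in C_0^\infty(\R)$ let $\widetilde h(s)=\int h(y)e^{sy}dy$. By \eqref{eq:Y} and Mellin inversion,
$$\frac1{2\pi i}\int_{\sigma=\pm1/8}Q(s)Y(s)\widetilde h(s)\,ds=\int Q\Bigl(-\frac d{dy}\Bigr)h\;d\mu_\pm .$$
By \eqref{eq:poly} we can shift the contour from one line to the other. So $Q(d/dy)(\mu_+-\mu_-)=0$ as a distribution, and $\mu_+-\mu_-$ is a smooth function. It is also purely atomic, so $\mu_+=\mu_-$.

Choose $u$ with $r_1(u)\ne0$, and let $m>1$ be prime to $S$. By unique factorization, the mass of $\mu_+$ at $\log(um)$ is $\alpha_1(m)r_1(u)$, and the mass of $\mu_-$ there is $0$. So $\alpha_1(m)=0$ for all $m>1$, and $D_1=1$.
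\end{proof}

It remains to see that $A_1(s,\omega_\nu)$ does depend on $\nu$. This comes from the factor $L^S(1+2s,\omega^2)$, which the Euler product $E_1$ is too small to cancel. Write
$$\log A_1(s,\omega_0)=\sum_m b(m)m^{-s}.$$
By Lemma \ref{lem:unr}, $\log A_1(s,\omega_\nu)=\sum_m b(m)\nu(m)m^{-s}$.

Let $n=[F:\Q]$, and let $F'$ be the Galois closure of $F$ over $\Q$. The group $\mathcal N$ has finitely many elements of any given order. So we can choose $\nu,\nu'$ with $d(\nu)=d(\nu')$ such that $\xi=\nu/\nu'$ has order greater than $2n[F':\Q]$. Viewed as a Galois character, $\xi$ still has order greater than $2n$ on $\operatorname{Gal}(\overline\Q/F')$.

By Chebotarev's theorem there are infinitely many primes $p$, prime to $S$ and split completely in $F$, for which $\xi(p)$ has order greater than $2n$. For these, Proposition \ref{prop:equal} gives
\begin{equation}\label{eq:zero}
b(p^{2k})=0,\qquad1\le k\le n .
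\end{equation}
On the other hand, by \eqref{eq:zj} the coefficient of $p^{-2ks}$ in $\log E_1(s,\omega_0)$ is $O(p^{-4k/3})$. The same is true for $\log L^S(3+2s,\omega_0^2)$. Therefore
$$b(p^{2k})=\frac1{kp^k}\sum_{v\mid p}\omega_0(\varpi_v)^{2k}+O(p^{-4k/3}).$$

Comparing with \eqref{eq:zero}, the first $n$ power sums of the $n$ numbers $\omega_0(\varpi_v)^2$, $v\mid p$, are $O(p^{-1/3})$. By Newton's identities their product is $O(p^{-1/3})$. But it has absolute value one, so for large $p$ we have a contradiction. This proves Theorem \ref{thm:main}.

Finally we deduce Corollary \ref{cor:maass}. Its first part is a case of Theorem \ref{thm:main}. For the second, the $f_i$ are even since $L(\half,f_i)\neq0$, so all the local signs in \eqref{eq:signs} are $+1$. If $\int f_1f_2f_3\neq0$, then $L(\half,f_1\times f_2\times f_3)\ne0$ by \cite{HK}. Now apply Corollary \ref{cor:count} with $\beta=1/3$.

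\end{document}
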